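# KAM tori for nonlinear plates of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Cantor families of small quasi-periodic solutions, with any number of frequencies, for the autonomous equation $u_{tt}+\Delta^2u+(V+\mu)u+f(x,u)=0$ on an arbitrary closed Riemannian surface or bounded Lipschitz planar domain. The result holds for almost every $\mu$, under finite-dimensional nondegeneracy conditions on the excited modes. The linearized flow along these solutions grows at most polynomially. We use no symmetry, no integrability of the geodesic flow and no spectral gaps. The only information needed about high eigenvalues is the remainder estimate in Weyl's law.

## 1. Introduction

### 1.1 Previous results

KAM theory for PDEs in dimension at least two has relied on special geometry.

- On $\mathbb T^d$, quasi-periodic solutions of Schrödinger and wave equations were constructed by Bourgain [Bo1, Bo2], Eliasson–Kuksin [EK], Procesi–Procesi [PP] and Wang [W].
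- Berti–Bolle [BB1, BB2] allowed multiplicative potentials, and so removed the need for eigenfunctions localized near exponentials. Berti–Maspero [BM] treated all flat tori.
- The plate (or beam) equation on $\mathbb T^d$ was treated by Geng–You [GY] and, for almost every mass with no other external parameter, by Eliasson–Grébert–Kuksin [EGK].
- Beyond tori, there are periodic solutions on Zoll manifolds [BBP], quasi-periodic solutions on spheres [GP], and quasi-periodic solutions of forced equations on compact homogeneous spaces ([BCP], and [CGJL] for plates).

These proofs separate the resonances by using the explicit structure of the Laplace spectrum. Berti, Corsi and Procesi [BCP] describe their theorem as a first step towards "the very hard problem of finding quasi-periodic solutions for NLW and NLS on any compact Riemannian manifold, if ever true". They note that the problem is open even for periodic solutions. On general manifolds, the strongest small-divisor result I know is the almost global existence theorem of [BBGI], which concerns finite times.

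We solve the corresponding problem for the plate equation in dimension two. To my knowledge, this is the first KAM theorem for a PDE with a local nonlinearity on general domains or manifolds of dimension greater than one. It applies, for example, to hyperbolic surfaces and to the stadium.

### 1.2 Results

Consider one of the following settings.

- **(a)** $M$ is a closed Riemannian surface.
- **(b)** $M\subset\mathbb R^2$ is a bounded Lipschitz domain and $\Delta^2$ is the square of the Dirichlet Laplacian (hinged plate).
- **(c)** $M\subset\mathbb R^2$ is a smooth bounded domain and $u=\partial_nu=0$ on $\partial M$ (clamped plate).

Let $V\in L^\infty(M)$ be real, and suppose $A=\Delta^2+V+\mu>0$. We study
$$u_{tt}+Au+f(x,u)=0,\qquad f(x,u)=a(x)u^3+O(u^4).\tag{1}$$
Here $f$ is real, measurable in $x$, and smooth in $u$ near $0$, with each $u$-derivative bounded uniformly in $x$.

Let $(\phi_j)$ be a real orthonormal eigenbasis, with $A\phi_j=\Omega_j^2\phi_j$ and $\Omega_j>0$. Choose any $\nu\ge1$ **simple** eigenvalues and number them $1,\dots,\nu$. The twist condition is
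$$\det G\ne0,\qquad G_{ij}=(2-\delta_{ij})\int_Ma\,\phi_i^2\phi_j^2\quad(1\le i,j\le\nu).\tag{Tw}$$
Neither simplicity nor (Tw) depends on $\mu$.

**Theorem 1.** *In each of the settings (a)–(c), assume (Tw). Then the following holds for almost every $\mu$ with $A>0$. For every compact box $\Xi\subset(0,\infty)^\nu$ there is $c>0$ such that, for every small $\varepsilon>0$ and all $\xi\in\Xi$ outside a set of measure at most $\varepsilon^c$, equation (1) has a solution $u=U(\omega t,x)$ with these properties.*

1. *The frequencies $\omega_i=\Omega_i+\frac{3\varepsilon}{8\Omega_i}(G\xi)_i$ are rationally independent.*
2. *$U\in C^\infty(\mathbb T^\nu;\operatorname{Dom}A)$, and $U=\sum_{i\le\nu}\sqrt{\varepsilon\xi_i}\cos\varphi_i\,\phi_i+O(\varepsilon)$ in $C^2(\mathbb T^\nu;\operatorname{Dom}A)$. In particular $(U,\omega\cdot\partial_\varphi U)$ is an embedded invariant torus.*
3. *The flow of (1) linearized along this torus has norm at most $C(1+|t|)^{C}$ on $\operatorname{Dom}A^{1/2}\times L^2$, with $C$ depending on the torus. So all Lyapunov exponents vanish.*

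For any $M$ and any choice of modes, (Tw) holds for an open dense set of smooth coefficients $a$ (see §2). For the pure cubic equation we can verify it for suitable modes.

**Corollary 2.** *Let $M$ be a closed surface, or a smooth bounded planar domain with hinged boundary conditions, whose Laplace spectrum is simple. For almost every $\mu>0$, the equation $u_{tt}+\Delta^2u+\mu u\pm u^3=0$ has families of invariant tori as in Theorem 1 of arbitrarily large dimension.*

Simplicity of the spectrum is generic [U]. Theorem 1 is a case of the following abstract result.

**Theorem 3.** *Let $M$ be a finite measure space and $A>0$ a real self-adjoint operator on $L^2(M)$ with compact resolvent. Let $\Omega_1,\dots,\Omega_\nu$ be simple, and put $\omega^0=(\Omega_1,\dots,\Omega_\nu)$. Assume (Tw) and the following.*

- **(H1)** *$A^{-1}:L^2\to L^\infty$ is bounded.*
- **(H2)** *For every $\kappa>0$ and $H\ge1$, $\ \#\{j:|\Omega_j-H|\le H^{1/2}\}\le C_\kappa H^{1/2+\kappa}$.*
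- **(NR)** *There are $\gamma>0$ and $\tau\ge1$ such that, for all $l\in\mathbb Z^\nu\setminus\{0\}$ and $\alpha,\beta\in\{0\}\cup\{\pm\Omega_j:j>\nu\}$,*
$$|\omega^0\cdot l+\alpha-\beta|\ge\gamma(|l|+|\alpha|+|\beta|)^{-\tau}.$$

*Then the conclusions of Theorem 1 hold for (1).*

Theorem 3 also applies, for almost every mass, to $(-\Delta)^p$ on any closed manifold of dimension $d\ge2$ when $p\ge2d-2$. It does not cover the wave or Schrödinger equation on a general surface, and those cases remain open. We do not prove reducibility of the linearized equation.

### 1.3 Method

We expand in Fourier series in time only. At frequency $H$, a resonance of (1) has width $O(\varepsilon/H)$. Resonances between pairs of eigenvalues are too numerous to be excluded. The key step (§5) shows that, for most $\omega$, they nevertheless cannot form long chains. Its proof is probabilistic and uses only (H2). It replaces the arithmetic separation lemmas of the earlier works.

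The autonomous problem also lacks the monotonicity in the parameter used in [BB1]. We show inductively that every approximate null vector either has a definite Krein signature or comes from the directions tangent to the family of tori (§7). A counting lemma, based on Atkinson's orthogonality relation for multiparameter eigenvalue problems [At], then excludes double resonances (§6).

The Newton and multiscale framework is that of Craig–Wayne [CW] and Bourgain [Bo2]. Working with polynomial decay and $L^2$ bounds comes from [BB1]. Describing the good parameters through the final solution is taken from [BCP]. Eliminating double resonances is a classical idea in localization theory [FSW].

## 2. Deduction of Theorem 1 and Corollary 2

**(H1) and (H2).** Both properties are unaffected by a bounded potential. (H1) follows from elliptic regularity in (a) and (c). In (b) it follows by comparing the Dirichlet Green function with that of a disc. (H2) follows from
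$$\#\{j:\Omega_j\le H\}=cH+O(H^{1/2}\log H).$$
See [Hö] for (a), [NS] for Courant's estimate in (b), and [SV, §1.2] for (c).

**(NR) holds for almost every $\mu$.** This is a standard argument, as in [DS]. Let $\mu$ range over a compact interval on which $A>0$. Write
$$h(\mu)=\omega^0\cdot l+\alpha-\beta=\sum_{i\in I}c_i\Omega_i,$$
where $|I|\le\nu+2$ and $c_i=l_i$ for $i\le\nu$. With $x_i=\Omega_i^{-2}$ we have $h^{(r)}=b_r\sum_i c_i\Omega_ix_i^r$, where $b_r\ne0$.

Choose $i_0\le\nu$ with $|l_{i_0}|\ge|l|/\nu$. Combine these derivatives using the coefficients of the polynomial $x\prod_{i\in I\setminus\{i_0\}}(x-x_i)$. Since $\Omega_{i_0}$ is simple, this gives
$$\max_{1\le r\le\nu+2}|h^{(r)}|\ge c|l|,$$
uniformly in $\alpha,\beta$. Also $|h^{(r)}|\le C|l|$ for $1\le r\le\nu+3$. The van der Corput sublevel estimate gives $|\{|h|\le\eta\}|\le C\eta^{1/(\nu+2)}$ for $\eta\le1$. There are $O(R^{\nu+4})$ triples with $|l|+|\alpha|+|\beta|\le R$. So (NR) holds almost everywhere with $\tau=(\nu+2)(\nu+5)$. Thus Theorem 3 implies Theorem 1.

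**(Tw) is open and dense in $a$.** Since $\det G$ is a polynomial in $a$, it suffices to find a finite combination of interior Dirac masses for which it is nonzero. Pick $x_0$ with $I=\{i\le\nu:\phi_i(x_0)\ne0\}$ nonempty. By induction on $\nu$, pick $a'$ for which the principal minor on the complement of $I$ is nonzero. For $a=t\delta_{x_0}+a'$, the coefficient of $t^{|I|}$ in $\det G$ is this minor times $\pm(2|I|-1)\prod_{i\in I}\phi_i(x_0)^4$. It is nonzero.

**Proof of Corollary 2.** Let $\lambda_j$ be the Laplace eigenvalues, and form the infinite symmetric matrix $G$ from all the modes, with $a=1$. A finite symmetric matrix of rank $\rho$ has a nonzero principal minor of order $\rho$. So it suffices to show that $G$ has infinite rank.

Suppose it has rank $\rho<\infty$. For each $t>0$, choose a unit vector $\alpha\in\mathbb R^{\rho+2}$ such that $\sum_i\alpha_i/i=0$ and the sequence $c_j=\sum_i\alpha_i\exp(-i\,t\lambda_j)$ satisfies $Gc=0$. (Here $i=1,\dots,\rho+2$.) Then
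$$2\Big\|\sum_jc_j\phi_j^2\Big\|_{L^2}^2=\sum_jc_j^2\|\phi_j\|_{L^4}^4.\tag{2}$$
Let $t\to0$ and use the short-time asymptotics of the heat kernel [MS].

On a closed surface, the diagonal heat kernel is $(4\pi t)^{-1}+O(1)$. So the left side of (2) is $O(1)$. The right side is at least $|M|^{-1}\sum c_j^2\ge c/t$, by Weyl's law.

On a smooth domain, the diagonal heat kernel at distance $y\sqrt t$ from the boundary is $(4\pi t)^{-1}(1-e^{-y^2}+o(1))$ for bounded $y$. So the left side is at least $ct^{-3/2}$. The bound $\|\phi_j\|_{L^4}^4\le C\lambda_j^{1/3}$ of [SS] makes the right side $O(t^{-4/3})$.

Both cases contradict (2). ∎

The rest of the paper proves Theorem 3.

## 3. Notation and a cutting lemma

Put $\zeta_i=3(G\xi)_i/(8\Omega_i)$. By (Tw), $\zeta$ ranges over a nondegenerate parallelepiped $Q$, and $\omega=\omega^0+\varepsilon\zeta$. Let $\mathbb P$ be normalized Lebesgue measure on $Q$. Setting $U=\sqrt\varepsilon\,u$, we must solve
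$$F(u):=(\omega\cdot\partial_\varphi)^2u+Au+\varepsilon g(u)=0,\qquad g(u)=\varepsilon^{-3/2}f(x,\sqrt\varepsilon\,u).$$
We look for $u$ real and even in $\varphi$. The map $g$ is smooth on bounded subsets of $L^\infty$, uniformly for small $\varepsilon$.

**Constants.** We choose, in this order:

1. a small $\delta=\delta(\nu)\le1/10$, fixed in §5;
2. $K$ large in terms of $\nu,\tau$;
3. an integer $s$ large in terms of $K,\delta$;
4. $\varepsilon$ small.

Constants $C,c$ do not depend on $\varepsilon$ or on the scales. Implied constants *in exponents*, as in $n^{O(1)}$ or $N^{O(K)}$, depend only on $\nu,\tau$. Put
$$n_*=\varepsilon^{-1/(20\tau)},\qquad m_*=n_*^{1/20}.$$
Thus $\varepsilon^{-1}=m_*^{O(1)}$ and $m_*^{-K}<\varepsilon$.

**Sequences.** We identify a function with its Fourier coefficients $v=(v_l)_{l\in\mathbb Z^\nu}$, where $v_l\in L^2(M)$. The indices $l$ are called *sites*. We write $\|v\|$ for the $\ell^2$ norm, $\|v\|_\infty=\sup_l\|v_l\|$, and $D$ for multiplication by $\omega\cdot l$. Vectors to which $A$ is applied lie in its domain.

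We write $B(c,r)$ for a Euclidean ball in $\mathbb Z^\nu$ centred at a site $c$. The set $\partial_R\Lambda$ consists of the sites within distance $R$ of both $\Lambda$ and its complement.

All our operators have the form
$$(Pv)_l=(A-d_l)v_l+\sum_kT_kv_{l-k},\qquad d_l\in\mathbb C.$$
Put $|T|_s=\sum_k(1+|k|)^s\|T_k\|$.

A site $l$ is **$(m,\beta)$-bad** for $P$ if some $w$ satisfies
$$\|w\|_\infty\le1,\qquad\|w_l\|\ge\tfrac12,\qquad\|(Pw)_{l'}\|\le\beta\ \text{ for all }l'\in B(l,3m).$$

**Lemma 4 (cutting).** *Let $|T|_0\le1$, $0<\beta\le1$ and $1\le m\le R^{7/8}$. Let $R$ be large in terms of $s$ and a bound for $|T|_s$. Let $\|v\|_\infty\le1$. Call a set $S$ clear if $\|(Pv)_l\|\le\alpha$ on $S$ and $S\cap\operatorname{supp}v$ contains no $(m,\beta)$-bad site. Put $\alpha'=\beta^{-1}(\alpha+R^{-s/2})$.*

*(a) If $B(c,R)$ is clear, then $\|v_c\|\le\alpha'$.*

*(b) If $\Lambda$ is finite and $\partial_{2R}\Lambda$ is clear, then $\|[P,1_\Lambda]v\|\le4|\Lambda|\alpha'$.*

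*Proof.* (a) Put $r=R^{9/10}$ and $b_j=\max_{B(c,jr)}\|v_l\|$. Suppose $b_0>\alpha'$. Since $R^{-s/2}<b_j\le1$, there is $j$ with $(j+1)r\le R$ and $b_{j+1}\le2b_j$. Let $l$ attain $b_j$, and put $w=1_{B(c,(j+1)r)}v/b_{j+1}$. Since $3m\le r/2$, on $B(l,3m)$ we have
$$\|(Pw)_{l'}\|\le\big(\alpha+|T|_s(r/2)^{-s}\big)/b_0\le\beta.$$
So $l$ is bad, a contradiction.

(b) We have $([P,1_\Lambda]v)_l=\sum_k(1_\Lambda(l-k)-1_\Lambda(l))T_kv_{l-k}$. For each $k$, at most $2|\Lambda|$ sites $l$ contribute. If $|k|\le R$, these have $l-k\in\partial_R\Lambda$, where (a) applies. The terms with $|k|>R$ contribute at most $2|\Lambda||T|_sR^{-s}$. ∎

We mostly use (b) as follows. Suppose a set of sites is divided into groups at mutual distance greater than $10R$. Then the $4R$-neighbourhoods $\Lambda$ of the groups are disjoint, and each $\partial_{2R}\Lambda$ avoids the whole set.

## 4. The Newton scheme

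Write $P[u]=F'(u)=A-D^2+\varepsilon g'(u)$. Say that $P[u]$ has property $\mathrm{Inv}(N,\beta)$ if:

- **(I1)** $\|P[u]v\|\ge\beta\|v\|$ for every even $v$ supported in $B(0,N)$;
- **(I2)** no site with $N/2\le|l|\le2N$ is $(N^{6/7},\beta)$-bad.

Changing the diagonal on $B(0,3N)$, and $T$ in the norm $|\cdot|_0$, by a total of $\beta'$ replaces $\beta$ by $\beta-\beta'$.

**Lemma 5.** *Let $P=P[u]$ have $\mathrm{Inv}(N,\frac14N^{-K})$, with $N$ large in terms of $s$ and $|T|_s$. For every real even $b$ supported in $B(0,N/2)$, there is a real even $h$ supported in $B(0,N)$ with $\|Ph-b\|\le N^{-s/10}\|b\|$.*

*Proof.* Let $\|b\|=1$ and $\eta=N^{-s/5}$. As $P$ is self-adjoint, $w=(P+i\eta)^{-1}b$ is even and $\|\eta w\|\le1$. Apply Lemma 4(b) to $P+i\eta$ and $\eta w$, with $\Lambda=B(0,N)$, $R=N/5$, $\alpha=0$ and $\beta=\frac18N^{-K}$. For $h=1_\Lambda w$ this gives
$$\|(P+i\eta)h-b\|\le C\eta^{-1}N^{\nu+K-s/2}\le\eta.$$
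By (I1), $\|h\|\le CN^K$. Hence $\|Ph-b\|\le C\eta N^K\le N^{-s/10}$. Take the real part. ∎

Put $N_k=\varepsilon^{-(41/40)^k}$ and $u^0=\sum_{i\le\nu}\sqrt{\xi_i}\cos\varphi_i\,\phi_i$.

**Proposition 6.** *There are sets $Q=Q_0\supset Q_1\supset\cdots$ and real even trigonometric polynomials $u_k(\zeta)$, defined on all of $Q$ and converging to a limit $u_\infty$, with the following properties.*

1. *Uniformly in $k\le\infty$, the function $u_k-u^0$ and its first two $\zeta$-derivatives are continuous in $\zeta$ and $O(\sqrt\varepsilon)$ in $C^{\nu+2}(\mathbb T^\nu;\operatorname{Dom}A)$. For some $C_0\ge1$, the function $T=\varepsilon g'(u_\infty)$ satisfies*
$$|T|_s+|\partial_\zeta T|_0+|\partial_\zeta^2T|_0\le C_0\varepsilon.\tag{3}$$
2. *If $\zeta\in Q_k$, then $x_j=-i\partial_{\varphi_j}u_k$ and $y_j=\partial_{\zeta_j}u_k$ satisfy*
$$\|P[u_\infty]x_j\|+\|P[u_\infty]y_j-2\varepsilon Dx_j\|\le N_{k+1}^{-K}.\tag{4}$$
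3. *If $\zeta\in Q_k$ and $P[u_\infty]$ has $\mathrm{Inv}(N_{k+1},N_{k+1}^{-K})$, then $\zeta\in Q_{k+1}$.*
4. *If $\zeta\in\bigcap_kQ_k$, then $u_\infty\in C^\infty(\mathbb T^\nu;\operatorname{Dom}A)$ and $F(u_\infty)=0$.*

*Proof.* **Initial approximation.** By (NR), the kernel of $L_0=(\omega^0\cdot\partial_\varphi)^2+A$ on even trigonometric polynomials is spanned by $\cos\varphi_i\,\phi_i$, $i\le\nu$. On the complement, $L_0$ is invertible one Fourier mode at a time.

Split $F(u)=0$ accordingly, and divide the kernel equation by $\varepsilon$. At $\varepsilon=0$, the system says that $u=\sum\rho_i\cos\varphi_i\,\phi_i$ with
$$\rho_i\Big(-2\Omega_i\zeta_i+\tfrac34\sum_jG_{ij}\rho_j^2\Big)=0.$$
It is solved by $u^0$. Its linearization there is block triangular, with invertible diagonal blocks $(\frac32\rho_iG_{ij}\rho_j)$ and $L_0$.

The system can therefore be solved to every order in $\sqrt\varepsilon$. By (H1), the coefficients are even trigonometric polynomials with values in $\operatorname{Dom}A$, smooth in $\zeta$. Truncating at a high fixed order gives $u_0$ with $\|F(u_0)\|\le N_0^{-2s}$ on $Q$.

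**Iteration.** We construct $u_k$, of degree at most $N_k$ and smooth in $\zeta$, such that
$$\|F(u_k)\|\le N_k^{-2s}\quad\text{on the }N_k^{-2K}\text{-neighbourhood of }Q_k\text{ in }Q.\tag{5}$$
For $k\ge1$ we also require, on all of $Q$,
$$\|A(u_k-u_{k-1})\|\le N_k^{-1.9s},\qquad\|A\partial_\zeta^j(u_k-u_{k-1})\|\le N_k^{-s/4}\quad(j=1,2).\tag{6}$$
These bounds keep $u_k$ bounded in $C^{s+\nu+1}(\mathbb T^\nu;\operatorname{Dom}A)$. They imply assertion 1, and also (3) for each $u_k$.

Given $u_k$, put $N=N_{k+1}$ and $P=P[u_k]$. Let $Q_{k+1}$ be the set of $\zeta\in Q_k$ at which $P$ has $\mathrm{Inv}(N,\frac12N^{-K})$. On its $2N^{-2K}$-neighbourhood $\mathcal O$, estimate (5) holds and $P$ has $\mathrm{Inv}(N,\frac14N^{-K})$.

Restrict $P$ to real even functions supported in $B(0,N)$, with the Hilbert norm $\|Av\|$. On $\mathcal O$, this restriction has norm at most $CN^2$ and is bounded below by $cN^{-K-2}$. Define the least-squares solution
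$$h=-(P^*P)^{-1}P^*\,1_{B(0,N/2)}F(u_k).$$
Let $\psi$ be a cutoff supported in $\mathcal O$, equal to $1$ on the $N^{-2K}$-neighbourhood of $Q_{k+1}$, with $|\partial^j\psi|\le C_jN^{2jK}$. Put $u_{k+1}=u_k+\psi h$.

We have $\|Ah\|\le N^{O(K)}\|F(u_k)\|$ and $N_k^{-2s}=N^{-80s/41}$. This gives the first bound in (6).

Let $M_k=1+\sup_Q\|A\partial_\zeta^3u_k\|$. The lower derivatives of $u_k$ are bounded, so the $C^3(Q)$ norm of $A\psi h$ is at most $N^{O(K)}M_k$. Since $\prod_{j\le k+1}N_j\le N^{41}$, both this norm and $M_{k+1}$ are at most $N^{O(K)}$. Interpolation between $C^0$ and $C^3$ gives the second bound in (6).

Bernstein's inequality gives $\|g(u_k)\|_{C^j}\le C_jN_k^j$ for every $j$. So the part of $F(u_k)$ outside $B(0,N/2)$ is $O(N^{-\infty})$. Where $\psi=1$, Lemma 5 and Taylor's formula give
$$\|F(u_{k+1})\|\le N^{-s/10}\|F(u_k)\|+N^{O(K)}\|F(u_k)\|^2+O(N^{-\infty}).\tag{7}$$
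Since $\frac1{10}+\frac{80}{41}>2$, this proves (5) at the next step.

**Assertions 2 and 3.** By (6), the potentials of $P[u_\infty]$ and $P[u_k]$ differ by at most $N_{k+1}^{-s}$ in $|\cdot|_0$. This proves 3.

The second derivatives of $F(u_k)$ in $\varphi$ and $\zeta$ are $O(N_k^2)$. Interpolating with (5), its first derivatives are $O(N_k^{2-s})$ on $Q_k$. Up to a factor $i$, these derivatives are $P[u_k]x_j$ and $P[u_k]y_j-2\varepsilon Dx_j$. This proves 2.

**Assertion 4.** By (5), $F(u_\infty)=0$. Suppose $\|F(u_k)\|=O(N_k^{-2s'})$ with $s'\ge s$. Then $\|A(u_k-u_{k-1})\|=O(N_k^{-1.9s'})$, so $|g'(u_k)|_{s''}$ is bounded for $s''=\lceil3s'/2\rceil$. For large $k$, Lemmas 4 and 5, and hence (7), hold with $s''$ in place of $s$. Since $\frac1{10}>\frac2{40}$, we get $\|F(u_k)\|=O(N_k^{-2s''})$. Repeating this proves smoothness. ∎

From now on $T=\varepsilon g'(u_\infty)$. Its coefficients are real, and $T_k=T_{-k}$. For $z=\theta+i\eta$, put
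$$P_z=A-(z+D)^2+T,\qquad E_l=\theta+\omega\cdot l,\qquad E=\theta+D.$$
Thus $P_0=P[u_\infty]$. Translating the sites by $q$ replaces $z$ by $z+\omega\cdot q$.

Given $\theta$, a site $l$ is **singular** if $|\Omega_j^2-E_l^2|\le4C_0\varepsilon$ for some $j$. Factoring the difference of squares gives
$$|\Omega_j^2-(E_l+i\eta)^2|\ge\max\big(|\Omega_j^2-E_l^2|,\ |\eta|(\Omega_j+|E_l|)\big).\tag{8}$$
By (3) and (8), *a site that is $(m,\beta)$-bad for $P_z$ with $\beta\le\varepsilon$ is singular.*

## 5. Chains of singular sites are short

If $k_1,\dots,k_r\in\mathbb Z^\nu$ are linearly independent, then one of their $r\times r$ minors is a nonzero integer. Hence, for all real $t_i$,
$$\mathbb P\big(|\omega\cdot k_i-t_i|\le\varepsilon\beta\ \text{ for }i=1,\dots,r\big)\le C\beta^r.\tag{9}$$

**Proposition 7.** *Outside a set of $\zeta$ of probability at most $\varepsilon^c$, the following holds for every $\theta\in\mathbb R$. If $l_0$ is singular and $|E_{l_0}|\ge m_*$, then every chain of singular sites starting at $l_0$, with steps of length at most $|E_{l_0}|^\delta$, stays in $B(l_0,|E_{l_0}|^{3/5})$.*

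*Proof.* Fix a dyadic $H\ge m_*/2$, and put $L=2H^\delta$ and $b=1/(60\nu)$. Throughout, $\delta$ and the exponent $\kappa$ in (H2) are small in terms of $\nu$.

A *link* is a triple $(j,j',k)$ with $\Omega_j,\Omega_{j'}\in[H/3,4H]$, $0<|k|\le L$ and
$$|\omega\cdot k-\Omega_{j'}+\Omega_j|\le16C_0\varepsilon/H.$$
Links do not depend on $\theta$. We impose three conditions on $\zeta$.

**(E1)** *There are at most $H^{1/2+b}$ links.*

A link has $|\Omega_j-\Omega_{j'}|\le CL$. By (H2), there are at most $CH^{3/2+2\kappa}$ such pairs. By (9), the expected number of links is at most $CL^\nu H^{1/2+2\kappa}\le H^{1/2+b/2}$. So (E1) fails with probability at most $H^{-b/2}$.

Next choose at most $H^{1/2}$ intervals $J\subset[H/3,4H]$ of length $H^{1/2+2b}$, such that every subinterval of half that length lies in one of them. By (H2), each $J$ contains at most $H^{1/2+3b}$ of the $\Omega_j$. Let $X_k(J)$ count the links $(j,j',k)$ with $\Omega_j,\Omega_{j'}\in J$. A *basis* will mean $\nu$ linearly independent integer vectors of length at most $L$. There are at most $H^{0.05}$ bases.

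**(E2)** *For every $J$ and every basis, $\prod_{i=1}^\nu(1+X_{k_i}(J))\le H^{0.7}$.*

Expand the product and use (9). Its expectation is at most $C(H^{1+6b}/H)^\nu=CH^{0.1}$. So (E2) fails with probability at most $CH^{0.5+0.05+0.1-0.7}=CH^{-0.05}$.

**(E3)** *We have $|\omega\cdot q|>16C_0\varepsilon/H$ for every nonzero $q\in\mathbb Z^\nu$ of the form*
$$q=\det(k_1,\dots,k_\nu)^{-1}\sum_iz_ik_i,\qquad z_i\in\mathbb Z,\quad\prod_i(1+|z_i|)\le H^{0.8},$$
*where $k_1,\dots,k_\nu$ is a basis.*

There are at most $CH^{0.85}(\log H)^\nu$ such $q$. By (9), (E3) fails with probability at most $H^{-0.1}$.

Summing over $H$, all three conditions hold for every $H$ outside a set of probability at most $\varepsilon^c$. Fix such a $\zeta$ and any $\theta$.

By symmetry, we may assume that the given starting site has $H\le E_l<2H$. Form a graph on the singular sites with $E_l\in[H/2,3H]$, joining two of them when their distance is at most $L$. Give each vertex a label $j(l)$ with
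$$|E_l-\Omega_{j(l)}|\le8C_0\varepsilon/H.$$
An edge from $l$ to $l'$ gives the link $(j(l),j(l'),l'-l)$.

**Claim.** Distinct vertices of a connected component have distinct labels.

Otherwise, take a shortest path $l^0,\dots,l^p$ joining distinct vertices with the same label. The labels of $l^0,\dots,l^{p-1}$ are distinct, so the steps give distinct links. By (E1), $p\le H^{1/2+b}$. All the eigenvalues along the path therefore lie in one interval $J$. Hence
$$0\ne q:=l^p-l^0=\sum_{0<|k|\le L}n_kk,\qquad0\le n_k\le X_k(J),\qquad|\omega\cdot q|\le16C_0\varepsilon/H.$$

List the vectors $k$ in order of decreasing $X_k(J)$. Keep each one that is not in the span of its predecessors. This gives a basis $k_1,\dots,k_\nu$, and every $k$ is a combination of those $k_i$ with $X_{k_i}(J)\ge X_k(J)$.

By Cramer's rule, the coefficients of this combination, multiplied by $\det(k_1,\dots,k_\nu)$, are integers of size at most $L^\nu$. Thus
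$$\det(k_1,\dots,k_\nu)\,q=\sum_iz_ik_i,\qquad|z_i|\le CL^{2\nu}X_{k_i}(J).$$
By (E2), $\prod(1+|z_i|)\le H^{0.8}$. This contradicts (E3) and proves the claim.

So every simple path uses distinct links. By (E1), each component has diameter at most $LH^{1/2+b}\le H^{0.55}$. In particular, the given chain can never leave the range $E_l\in[H/2,3H]$, and the proposition follows. ∎

## 6. Double resonances are rare

The next lemma requires nondegeneracy only on the approximate null vectors in question.

**Lemma 8 (counting).** *Let $\Gamma\ge100$, and let $x$ range over a rectangle in $\mathbb R^2$ with sides at most $\Gamma$. For $i=1,2$, let $L_i(x)=A_i+B_i(x)$ be self-adjoint operators on Hilbert spaces. Assume that:*

- *$A_i\ge0$ has compact resolvent and at most $d$ eigenvalues in $[0,\Gamma^4]$, where $d\ge1$;*
- *$B_i$ has $C^2$ norm at most $\Gamma$.*

*Let $\eta\le1$. Let $Z$ be the set of $x$ for which there are unit vectors $v_1,v_2$ with*
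$$\|L_i(x)v_i\|\le\eta,\qquad\Big|\det\big(\langle\partial_jL_i(x)v_i,v_i\rangle\big)_{i,j}\Big|\ge1.$$
*Then $Z$ is covered by $C(\Gamma d)^6$ discs of radius $C(\Gamma d)^2\eta$, with $C$ absolute.*

*Proof.* Cut the rectangle into cells with sides at most $\rho=c(\Gamma d)^{-2}$, where $c$ is small. It suffices to show that no cell contains $2d^2$ points of $Z$ at mutual distance at least $\eta/\rho$. Suppose that one does. Fix a point $x_0$ of that cell, and put
$$S=\partial_1L_1(x_0)\otimes\partial_2L_2(x_0)-\partial_2L_1(x_0)\otimes\partial_1L_2(x_0).$$
Then $\|S\|\le2\Gamma^2$. Attach the vector $w=v_1\otimes v_2$ to each of the points. We have $|\langle Sw,w\rangle|\ge1-C\Gamma^2\rho\ge3/4$.

For two different points $x,x'$, self-adjointness gives $|\langle(L_i(x)-L_i(x'))v_i,v_i'\rangle|\le2\eta$. So the matrix $Y=(\langle\partial_jL_i(x_0)v_i,v_i'\rangle)$ satisfies
$$|Y(x-x')|\le C\Gamma\rho\,|x-x'|.$$
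It follows that $|\langle Sw,w'\rangle|=|\det Y|\le C\Gamma^2\rho\le1/(8d^2)$. The matrix $\mathcal G=(\langle Sw,w'\rangle)_{w,w'}$, of order $2d^2$, therefore has $\|\mathcal G^{-1}\|\le2$.

On the other hand, $\|A_iv_i\|\le2\Gamma$. So there is a projection $\Pi$ of rank at most $d^2$ with $\|w-\Pi w\|\le4\Gamma^{-3}$ for every $w$. The matrix $\mathcal G'=(\langle S\Pi w,w'\rangle)$ has rank at most $d^2$. By the Cauchy–Schwarz inequality for Hilbert–Schmidt norms, $\mathcal G-\mathcal G'$ has trace norm at most $2d^2\cdot2\Gamma^2\cdot4\Gamma^{-3}$.

Now $\mathcal G^{-1}(\mathcal G-\mathcal G')$ is the identity on $\ker\mathcal G'$. Hence $d^2\le32d^2/\Gamma$, a contradiction. ∎

Fix $\theta$, and put $c_0=\frac14\min_j\Omega_j$. For a finitely supported unit vector $v$, define
$$\sigma(v)=|\langle Ev,v\rangle|-\tfrac12\langle|E|v,v\rangle.$$

- $v$ is **definite** if $\sigma(v)\ge c_0$.
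- $v$ is an **$r$-quasimode** if it is supported in a ball of radius $r$ and $\|P_\theta v\|\le r^{-K}$.
- A site $c$ is **$r$-resonant** if $|E_c|\le r^{-K/3}$, or if $B(c,r)$ supports a definite $r$-quasimode.

**Proposition 9.** *Outside a set of $\zeta$ of probability at most $\varepsilon^c$, we have*
$$|\omega\cdot l|\ge\varepsilon^2|l|^{-\nu-1}\qquad(l\ne0),\tag{10}$$
*and, for all $\theta\in\mathbb R$ and $r\ge m_*$, there are no $r$-resonant sites $c_1,c_2$ with*
$$|E_{c_1}|\le r^5,\qquad7r\le|c_1-c_2|\le r^5.$$

*Proof.* By (9), inequality (10) fails with probability $O(\varepsilon)$.

For the second assertion, translate so that $c_1=0$. Fix a dyadic $R\ge m_*/2$ and a site $c_2$ with $0<|c_2|\le(2R)^5$. Consider all $r\in[R,2R]$. Let $\omega$ move with unit speed along a line in the direction $e=c_2/|c_2|$, with parameter $t$. We apply Lemma 8 with $x=(\theta,t)$, $|\theta|\le(2R)^5$ and $\eta=R^{-K/3}$.

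According to the type of resonance, let $L_i$ be the scalar $E_{c_i}$ or the compression of $P_\theta$ to $B(c_i,2R)$. There are four choices. By (3), $|\partial_tT|_0\le C$ and $|\partial_t^2T|_0\le C/\varepsilon$. Together with (H2), this allows $\Gamma,d=R^{O(1)}$.

Put $a_i=\langle\partial_\theta L_iv_i,v_i\rangle$ and $b_i=\langle\partial_tL_iv_i,v_i\rangle$. In the scalar case, $a_i=1$ and $b_i=c_i\cdot e$. For a definite quasimode,
$$a_i=-2\langle Ev_i,v_i\rangle,\qquad b_i=-2\sum_lE_l\,(l\cdot e)\|(v_i)_l\|^2+O(1).$$
Definiteness gives $|a_i|\ge2c_0$ and $|b_i/a_i-c_i\cdot e|\le2r+C\le3r$. In all cases,
$$|a_1b_2-a_2b_1|\ge|a_1a_2|\,(|c_2|-6r)\ge1.$$

So $(\theta,t)\in Z$. By Lemma 8, the corresponding values of $t$ have measure at most $R^{O(1)-K/3}$. The conditions defining $Z$ are closed in $(\theta,\omega)$, since $A$ has compact resolvent. Hence Fubini's theorem applies.

Passing to $\mathbb P$ costs a factor $C/\varepsilon\le R^{O(1)}$, and there are $R^{O(1)}$ choices of $c_2$. For large $K$ the total is at most $R^{-1}$. Sum over $R$. ∎

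## 7. The structure of quasimodes

Fix $\zeta$ outside the exceptional sets of Propositions 7 and 9. In this section assume $\zeta\in Q_k$, and put $N=N_{k+1}$.

Let $e_1,\dots,e_\nu$ be the standard basis of $\mathbb Z^\nu$. Let $\mathcal T_q$ be the $2\nu$-dimensional space spanned by the vectors $\phi_j$ placed at the sites $q\pm e_j$, for $j\le\nu$. For a finitely supported unit vector $v$ we use the following terms.

- $v$ is **tangential** at $q$ if $|E_q|\le\varepsilon^{1/3}$ and $\operatorname{dist}(v,\mathcal T_q)\le\frac12$.
- $v$ is **$n$-tangential** if this holds for some $q$ with distance at most $\frac12-\frac1n$.
- $v$ is **$n$-definite** if $\sigma(v)\ge c_0+\frac1n$.

If $v$ is supported in $B(c,n)$ and $|E_c|\ge(|\omega|+1)n$, then $E$ has constant sign on that ball and $\sigma(v)\ge n/2$. For $n\ge m_*$, such a vector is $n$-definite. We call this the *trivial case*.

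**Lemma 10.** *Let $v$ be tangential at $q$, and let $z=\theta+i\eta$ with $|\eta|\le\varepsilon^{1/3}$. Put $\lambda=\|P_zv\|+N^{-K}$. Then $|z+\omega\cdot q|^2\le C\lambda$. If moreover $q=0$, $z=0$ and $v$ is even, then $\varepsilon\le C\lambda$.*

*Proof.* Translate so that $q=0$. The operator $P_z=P_0-z(2D+z)$ is symmetric for the bilinear pairing $(v,w)=\sum_l\int_Mv_lw_l$. Put
$$X_j=(2D+z)x_j,\qquad Y_j=(2D+z)y_j+\varepsilon x_j.$$
Pair $P_zv$ with $x_j$ and with $y_j$. By (4),
$$|z(v,X_j)|\le C\lambda,\qquad|\varepsilon(v,X_j)-z(v,Y_j)|\le C\lambda.\tag{11}$$

As $\varepsilon\to0$, the vectors $X_j$ and $Y_j$ converge uniformly to the sequences $2(\omega^0\cdot l)\,l_ju^0_l$ and $2(\omega^0\cdot l)\,\partial_{\zeta_j}u^0_l$. The first family is a basis of the even part of $\mathcal T_0$. The second is a basis of the odd part, because $\zeta\mapsto(\sqrt{\xi_j})_j$ is a diffeomorphism. Since $\operatorname{dist}(v,\mathcal T_0)\le\frac12$, we obtain
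$$\max_j\big(|(v,X_j)|+|(v,Y_j)|\big)\ge c.$$
With (11), this gives $|z|^2\le C\lambda$. If $z=0$ and $v$ is even, then $Y_j$ is odd, so $(v,Y_j)=0$. Then (11) gives $\varepsilon\le C\lambda$. ∎

**Lemma 11 (small scales).** *Let $\theta\in\mathbb R$.*

*(a) If $l,l'$ are singular and $|l-l'|,|E_l|,|E_{l'}|\le n_*^4$, then $|l-l'|\le2$.*

*(b) Let $m_*\le n\le n_*$. A unit vector $v$ supported in a ball of radius $n$, with $\|(A-E^2)v\|\le2C_0\varepsilon$, is $n$-definite or $n$-tangential.*

*Proof.* Consider the pairs $(l,j)$ with $|\Omega_j^2-E_l^2|\le\varepsilon^{1/2}$. Let $\pm$ be the sign of $E_l$. Assign to such a pair
$$(q,\alpha)=(l,\pm\Omega_j)\ \text{ if }j>\nu,\qquad(q,\alpha)=(l\mp e_j,0)\ \text{ if }j\le\nu.$$
Then $|E_q-\alpha|\le C\varepsilon^{1/2}$. For two pairs obeying the size bounds in (a),
$$|\omega^0\cdot(q-q')-\alpha+\alpha'|\le C\varepsilon^{1/2}.$$
If $q\ne q'$, (NR) bounds the left side below by $cn_*^{-4\tau}=c\varepsilon^{1/5}$. So $q=q'$, and either both pairs or neither have $j\le\nu$. This proves (a).

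For (b), outside the trivial case we have $|E_l|\le Cn$ on the ball. Up to an error $O(\varepsilon^{1/2})$, the vector $v$ is supported on pairs as above. If these have $j\le\nu$, then $v$ is $n$-tangential at $q$. Otherwise they all lie at the single site $q$, and $\sigma(v)\ge2c_0-Cn\varepsilon^{1/2}\ge c_0+1/n$. ∎

Call a site **$n$-bad** if it is $(n,n^{-K})$-bad for $P_\theta$.

**Proposition 12.** *For every $\theta\in\mathbb R$ and $m_*\le n\le N$, the following hold.*

- **(A$_n$)** *Every $n$-quasimode is $n$-definite or $n$-tangential.*
- **(B$_n$)** *Two $n$-bad sites with $|E_l|\le n$ are at distance at most $n$ or at least $n^3$.*

*If $n>n_*$, the following also hold, with $r=n^{3/4}$.*

- **(C$_n$)** *Let $z=\theta+i\eta$ with $|\eta|\le n^{-K}$. Let $|E_c|\le n^{6/5}$ and $n^{-(\nu+5)K}\le\alpha\le n^{-K}$. Suppose $\|v\|_\infty\le1$ and $\|(P_zv)_l\|\le\alpha$ on $B(c,3n)$. Then there are at most $Cn^\nu$ disjoint sets $\Lambda$, each of diameter at most $r$, such that $\|P_z1_\Lambda v\|\le n^{K/10}\alpha$ for each of them, and $\|v_l\|\le n^{-K/2}$ at all other sites of $B(c,n)$.*
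- **(D$_n$)** *Every $n$-bad site with $|E_l|\le n^{6/5}$ is within $r+1$ of an $r$-resonant site.*

*Proof.* For $n\le n_*$, this follows from Lemma 11, since $n^{-K}\le\varepsilon$. Let $n>n_*$, and assume the proposition at all scales up to $n^{4/5}$. By (A$_r$) and Lemma 10,

$(*)$ if $B(c,r)$ supports an $r$-quasimode, then there is an $r$-resonant site within $r+1$ of $c$.

**Proof of (C$_n$).** Put $m=n^{1/20}$. We use Lemma 4 with $R=m^\delta/10$ and with $R=m^2$. In both cases $R^{-s/2}\le\alpha$, by the choice of $s$.

*High frequencies.* Let $R=m^\delta/10$, and join singular sites at distance at most $10R$. Consider the components containing a site of $B(c,2n)$ with $|E_l|\ge m$. By Proposition 7, they have diameter at most $Cn^{18/25}$. Their $4R$-neighbourhoods $\Lambda$ are disjoint and have diameter at most $r$. Each $\partial_{2R}\Lambda$ contains no singular site.

Lemma 4(b), applied with $(1,\varepsilon)$-bad sites, gives $\|P_z1_\Lambda v\|\le n^{O(1)}\alpha$. Let $v'$ be $v$ with these pieces removed. Then $\|(P_zv')_l\|\le n^{O(1)}\alpha$ on $B(c,3n)$.

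*Low frequencies.* On $B(c,3n)$, the diagonals of $P_z$ and $P_\theta$ differ by $O(n^{6/5-K})$. Suppose a site of $B(c,2n)\cap\operatorname{supp}v'$ is $(m,\frac12m^{-K})$-bad for $P_z$. Then it is $m$-bad, hence singular. Since it was not removed, it has $|E_l|<m$.

By (B$_m$), the $m$-bad sites with $|E_l|\le m$ form groups of diameter at most $m$, at mutual distance at least $m^3$. Let $R=m^2$, and take the $4R$-neighbourhoods $\Lambda'$ of the groups that meet $B(c,3n/2)$. Lemma 4(b) gives
$$\|P_z1_{\Lambda'}v'\|\le n^{O(1)}m^K\alpha\le n^{K/10}\alpha.$$
Add to our family the sets $\Lambda'$, with the earlier sets removed from them.

*The remainder.* Let $v''$ be $v'$ with these pieces removed. Its support contains no $(m,\frac12m^{-K})$-bad site of $B(c,3n/2)$. On that ball, $\|(P_zv'')_l\|\le n^{O(1)}m^K\alpha$. By Lemma 4(a),
$$\|v''_l\|\le n^{O(1)}m^{2K}\alpha\le n^{-K/2}\quad\text{on }B(c,n).$$

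**Proof of (D$_n$).** Let $v$ witness that $l$ is $n$-bad. Apply (C$_n$) with $c=l$, $z=\theta$ and $\alpha=n^{-K}$. One of the pieces contains $l$, so it has norm at least $\frac12$. After normalization it is an $r$-quasimode supported in $B(l,r)$, because $2n^{-0.9K}\le r^{-K}$. Now use $(*)$.

**Proof of (B$_n$).** By (D$_n$) and Proposition 9, the distance is at most $9r+2\le n$ or at least $r^5-2r-2\ge n^3$.

**Proof of (A$_n$).** Let $v$ be an $n$-quasimode supported in $B(c,n)$. Outside the trivial case, $|E_l|\le Cn$ on this ball. Apply (C$_n$), and discard the pieces of norm less than $n^{-\nu-3}$. The sum $w$ of the remaining pieces satisfies
$$\|v-w\|\le Cn^{-3},\qquad\|P_\theta w\|\le Cn^{\nu-0.9K}.$$

Each remaining piece becomes an $r$-quasimode after normalization, since $n^{\nu+3-0.9K}\le r^{-K}$. By $(*)$, each has an $r$-resonant site nearby. By Proposition 9, these sites are within $7r$ of one another. So $w$ is supported in a ball of radius $Cr\le n^{4/5}$, and $w/\|w\|$ is an $n^{4/5}$-quasimode.

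By induction, $w/\|w\|$ is $n^{4/5}$-definite or $n^{4/5}$-tangential. Replacing it by $v$ changes $\sigma$ by $O(n^{-2})$, and changes the distance to $\mathcal T_q$ by $O(n^{-3})$. Both errors are smaller than $n^{-4/5}-n^{-1}$. ∎

## 8. Proof of Theorem 3

### 8.1 Existence

Let $\zeta$ lie outside the exceptional sets of Propositions 7 and 9. Suppose $\zeta\in Q_k$, and put $N=N_{k+1}\ge\varepsilon^{-1}$. We check $\mathrm{Inv}(N,N^{-K})$ for $P_0$.

*Condition (I1).* If it fails, there is an even $N$-quasimode $v$ supported in $B(0,N)$, at $\theta=0$. Evenness gives $\langle Ev,v\rangle=0$, so $v$ is not definite. By (A$_N$), it is tangential at some $q$ with $|q|\le N+1$. Lemma 10 gives $|\omega\cdot q|\le CN^{-K/2}$, so $q=0$ by (10). The last part of Lemma 10 then gives $\varepsilon\le CN^{-K}$, which is false.

*Condition (I2).* Put $n=N^{6/7}$ and $r=n^{3/4}$. A site violating (I2) is $n$-bad and has $|E_l|\le CN\le n^{6/5}$. By (D$_n$), there is an $r$-resonant site $c$ with $N/3\le|c|\le3N$. The origin is also $r$-resonant, because $E_0=0$. Since $7r\le N/3$ and $3N\le r^5$, this contradicts Proposition 9.

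By Proposition 6(3), $\zeta\in Q_{k+1}$. So $\zeta$ lies in every $Q_k$, and $U=\sqrt\varepsilon\,u_\infty$ is a smooth solution. Conclusions 1 and 2 follow from (10) and Proposition 6(1). The excluded parameters have measure at most $\varepsilon^c$.

### 8.2 The linearized flow

For these $\zeta$, the results of §7 hold at all scales. Lemma 10 holds without the term $N^{-K}$. For $z=\theta+i\eta$ with $\eta\ne0$, put
$$\hat\eta=\min(|\eta|,\varepsilon),\qquad\alpha=\hat\eta^{\nu+5}.$$

**Step 1: $\|P_zv\|_\infty\ge\alpha\|v\|_\infty$ for bounded $v$.** Suppose instead that $\|v\|_\infty=1$, $\|v_c\|\ge\frac12$ and $\|P_zv\|_\infty\le\alpha$. By (8), $c$ is singular and $|\eta|(1+|E_c|)\le C\varepsilon$.

Put $n=\max(n_*,\hat\eta^{-1/K})$. We find a set $\Lambda\ni c$ such that $w=1_\Lambda v/\|1_\Lambda v\|$ is definite or tangential, and $\|P_zw\|\le C\hat\eta^4$.

- *Case $|E_c|\ge n$.* Let $R=n^\delta/10$, and join singular sites at distance at most $10R$. Take for $\Lambda$ the $4R$-neighbourhood of the component of $c$. By Proposition 7, $\Lambda\subset B(c,2|E_c|^{3/5})$. So $w$ is definite and $|\Lambda|\le\hat\eta^{-\nu}$. Lemma 4(b) with $\beta=\varepsilon$ gives the bound.
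- *Case $|E_c|<n=n_*$.* Take $\Lambda=B(c,n)$ and $R=n/4$. Lemmas 11(a) and 4(b) give the bound. By (8), $\|(A-E^2)w\|\le2C_0\varepsilon$, so Lemma 11(b) applies.
- *Case $|E_c|<n$ and $n>n_*$.* Here $|\eta|=\hat\eta=n^{-K}$. Take the set from (C$_n$) that contains $c$. The bound holds, and $\|P_\theta w\|\le Cn^{1-K}$. So $w$ is an $n^{3/4}$-quasimode, and (A$_{n^{3/4}}$) applies.

If $w$ is definite, then $|\operatorname{Im}\langle P_zw,w\rangle|=2|\eta||\langle Ew,w\rangle|\ge2c_0\hat\eta$. If $w$ is tangential, Lemma 10 gives $\hat\eta^2\le C\|P_zw\|$. Both contradict $\|P_zw\|\le C\hat\eta^4$.

**Step 2: an $\ell^2$ bound.** Let $\psi(l)=(1+|l-c|/L)^{-\nu}$. By (3), $\|[T,\psi]v\|_\infty\le CL^{-1}\|\psi v\|_\infty$. Take $L=2C/\alpha$ and apply Step 1 to $\psi v$. This gives $\|v_c\|\le2\alpha^{-1}\|\psi P_zv\|$. Squaring and summing over $c$ gives
$$\|v\|\le C\alpha^{-1-\nu/2}\|P_zv\|\qquad(v\in\ell^2).\tag{12}$$

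**Step 3: the flow.** On $L^2(\mathbb T^\nu;\operatorname{Dom}A^{1/2}\times L^2)$, consider
$$\mathcal L_0(h,p)=(p-\omega\cdot\partial_\varphi h,\,-Ah-\omega\cdot\partial_\varphi p),\qquad\mathcal L(h,p)=\mathcal L_0(h,p)-(0,Th).$$
The operator $\mathcal L_0$ is skew-adjoint. The norm of $e^{t\mathcal L}$ is the supremum, over initial phases, of the norm of the linearized flow at time $t$.

Let $(\mathcal L-iz)(h,p)=W$, and put $(h^0,p^0)=(\mathcal L_0-iz)^{-1}W$. Subtracting the two equations gives $P_z(h-h^0)=-Th^0$. We have $\|(\mathcal L_0-iz)^{-1}\|\le1/|\eta|$, so (12) bounds $\|h\|$. The identity
$$(h,p)=(\mathcal L_0-iz)^{-1}\big(W+(0,Th)\big)$$
then gives $\|(h,p)\|\le\hat\eta^{-O(1)}\|W\|$.

The operator $\mathcal L-iz$ is invertible for large $|\eta|$. By this bound and connectedness, it is invertible for all $\eta\ne0$, with the same bound.

Finally we use [RV, Theorem 1.1]. It states that if the generator of a $C_0$-semigroup on a Hilbert space satisfies $\|(\lambda-\mathcal L)^{-1}\|\le\Phi(1/\operatorname{Re}\lambda)$ for $\operatorname{Re}\lambda>0$, with $\Phi$ nondecreasing, then $\|e^{t\mathcal L}\|=O(\Phi(t))$ as $t\to\infty$. Applying it to $\pm\mathcal L$ gives conclusion 3. This completes the proof of Theorem 3. ∎
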